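\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CX}{\mathcal{X}}
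\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\ib}{{\bar{\imath}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Equivariant categories need not be geometric]{Equivariant categories and twisted forms of geometric categories need not be geometric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every non-trivial finite group $G$ we construct an action of $G$ on an admissible subcategory of the derived category of a smooth complex projective variety whose equivariant category is not admissible in the derived category of any smooth proper variety. This answers a question of Perry. We also show that geometricity does not descend along quadratic field extensions. The examples are modelled on Fukaya categories of closed surfaces with coefficients, and are detected by negative $K$-theory.
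\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Equivariant categories}
A dg category over a field $k$ is \emph{geometric}, or of geometric origin, if it is an admissible subcategory of $\Perf(X)$ for a smooth proper $k$-scheme $X$. Geometric categories are smooth and proper, and over $\BC$ they inherit a Hodge theory from $X$ \cite{PerryIHC}.

Let a finite group $G$ act on a geometric category $\CA$ in characteristic zero. The equivariant category $\CA^G$ is again smooth and proper \cite[Prop.~3.15]{BP}. It is geometric if the action comes from an action on an ambient smooth projective variety \cite{BLS}. Perry raised the question whether $\CA^G$ is always geometric, and proved this for many actions on $\Perf(X)$ through the identity component of the group of auto-equivalences \cite[Sec.~5]{Perry}. The geometricity of $\CA^G$ appears as a hypothesis in \cite[Sec.~3]{Perry} and in the work of Perry, Pertusi and Zhao on Enriques categories \cite{PPZ}.

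Our first result is that the answer is negative for every group.

\begin{thm}\label{thm:main}
Let $G$ be a non-trivial finite group. There exist a smooth complex projective variety $X$, an admissible subcategory $\CA\subset\Perf(X)$ and an action of $G$ on $\CA$ such that
\[ K_{-1}(\CA^G)\neq 0. \]
In particular, $\CA^G$ is not geometric. If $G$ has even order, then for any complex elliptic curve $E$ we can arrange that $K_{-1}(\CA^G)$ surjects onto $E(\BC)$.
\end{thm}

Here we use that the bounded derived category of a Noetherian abelian category has no negative $K$-groups \cite{Schlichting}, and that this passes to admissible subcategories. Hence $\CA^G$ is not even admissible in the derived category of a smooth proper Deligne--Mumford stack. By \cite{AGH} it has no bounded $t$-structure, so the action of $G$ preserves no bounded $t$-structure and no stability condition on $\CA$.

\subsection{Twisted forms}
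The same question can be asked for Galois groups.

\begin{thm}\label{thm:forms}
Let $k=\BC(x,y)$ and $k'=k(\sqrt{y})$. There exists a smooth proper category $\CA$ over $k$ which is not geometric, but for which $\CA\otimes_k k'$ is geometric over $k'$.
\end{thm}

\subsection{Closed surfaces}
Both results come from one construction. Given auto-equivalences $\Phi=(\Phi_1,\dots,\Phi_m)$ of a category $\CD$, consider the coinvariants
\[ K_0(\CD)_\Phi=K_0(\CD)\Big/\sum_i(1-\Phi_i)K_0(\CD). \]

\begin{thm}\label{thm:construction}
Let $k$ be a field containing $\BC$. To a smooth proper category $\CD$ over $k$ with auto-equivalences $\Phi=(\Phi_1,\dots,\Phi_m)$ one can associate a smooth proper category $\CA(\CD,\Phi)$ with the following properties.
\begin{enumerate}
\item[(a)] If $\CD$ has no negative $K$-groups, then
\[ K_{-1}(\CA(\CD,\Phi))\cong\Lambda\otimes K_0(\CD)_\Phi, \]
where $\Lambda$ is a finitely generated abelian group of positive rank which depends only on $m$.
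\item[(b)] If $\CD$ has a full exceptional collection and $K_0(\CD)_\Phi=0$, then $\CA(\CD,\Phi)$ is admissible in $\Perf(X)$ for a smooth projective variety $X$ over $k$.
\item[(c)] The construction commutes with field extensions. If a finite group $G$ acts on $\CD$ and the $\Phi_i$ are $G$-equivariant, then $G$ acts on $\CA(\CD,\Phi)$ and
\[ \CA(\CD,\Phi)^G\cong\CA(\CD^G,\Phi^G). \]
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} is thereby reduced to finding a pair $(\CD,\Phi)$ as in (b) whose coinvariants no longer vanish after passing to $\CD^G$. We find such pairs among quivers of type $A$ and weighted projective lines.

The picture behind Theorem~\ref{thm:construction} is the following; it is not used in the proofs. The category $\CA(\CD,\Phi)$ plays the role of the Fukaya category of a closed surface $\Sigma$ with coefficients in a local system of categories $\CC$, and its $K_{-1}$ is the homology group $H_0(\Sigma,K_0(\CC))$. The Euler class of $\Sigma$ obstructs a $\BZ$-grading on the Fukaya category. We cancel it by choosing coefficients for which a non-zero shift is a product of commutators.

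\subsection{Related work}
Orlov asked whether every smooth proper dg category is geometric \cite[Question~4.4]{Orlov}, and proved that categories admissible in smooth projective varieties are stable under gluing. Our examples also answer this question negatively. Their point is that geometricity is already lost under the two operations above. In the positive direction, Efimov \cite{Efimov} gave a $K$-theoretic criterion for a smooth proper category to embed into one with a full exceptional collection. Part (b) of Theorem~\ref{thm:construction} rests on his criterion, which we recall in Section~\ref{subsec:geometric}.

Topological Fukaya categories of punctured surfaces are studied in \cite{HKK}, and versions with coefficients in \cite{Christ,Mamaev}. Dyckerhoff \cite{Dyckerhoff} expressed their $\mathbb{A}^1$-homotopy invariants through the homology of the surface. Our model in Section~\ref{sec:surfaces} adapts the Auslander orders of Burban--Drozd \cite{BD} and Lekili--Polishchuk \cite{LP}. The idea of gluing Fukaya categories along punctures is due to Lee \cite{Lee} and Pascaleff--Sibilla \cite{PS}; the latter treat closed surfaces in the $2$-periodic setting.

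Theorem~\ref{thm:main} has a classical analogue in topology: the fixed set of a $\BZ/p$-action on a contractible complex can have homology of order prime to $p$ \cite{Jones}.

\subsection{Open questions}
In our examples the group acts on an admissible subcategory and not on all of $\Perf(X)$. The following special case of Perry's question is not decided here.

\begin{question}
Let a finite group $G$ act on $\Perf(X)$, where $X$ is a smooth complex projective variety. Is $\Perf(X)^G$ geometric?
\end{question}

\subsection{Plan of the paper}
The first part contains the general constructions. In Section~\ref{sec:fillings} we glue two smooth categories along a $2$-periodic one to obtain a smooth proper category. The pieces are built in Section~\ref{sec:surfaces}. The second part contains the applications. We prove Theorem~\ref{thm:construction} in Section~\ref{sec:closed}, and Theorems~\ref{thm:main} and~\ref{thm:forms} in Section~\ref{sec:proofs}.

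\subsection{Conventions}
We work over a field $k\supset\BC$. A category is a small idempotent complete $k$-linear stable $\infty$-category, or equivalently a dg category up to Morita equivalence. Functors, fiber products and group actions are taken in this sense, see \cite[Sec.~3]{BP}. Generation allows direct summands, and tensor products and Verdier quotients are idempotent completed. A localization is a Verdier quotient functor. We write $\hom$ for morphism complexes, $\Hom^i$ for their cohomology, and $D(\CA)$ for the Ind-completion of $\CA$. A category is proper if all $\Hom^*(a,b)$ are finite-dimensional, and smooth if its diagonal bimodule is compact.

A localizing invariant is a functor from categories to spectra which takes Verdier sequences to fiber sequences. It is additive for semiorthogonal decompositions and for triangles of functors. Our main example is non-connective $K$-theory $K$ \cite{Schlichting,BGT}.

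\part{Gluing along punctures}

\section{Fillings}\label{sec:fillings}

\subsection{Definition}
Let $v$ be a variable of cohomological degree $2$, and let $\CS$ be a smooth category which is linear over $k[v^{\pm1}]$. For a functor $r\colon\CB\to\CS$ and a sign $\epsilon=\pm1$ consider the following condition.
\begin{enumerate}
\item[$(*_\epsilon)$] For all $a,b\in\CB$ the spaces $\Hom^i(a,b)$ are finite-dimensional, vanish for $\epsilon i\ll0$, and map isomorphically to $\Hom^i(ra,rb)$ for $\epsilon i\gg0$.
\end{enumerate}
By the five lemma it suffices to check this for $a,b$ in a set of generators.

\begin{defn}
A \emph{filling of sign $\epsilon$} of $\CS$ is a smooth category $\CB$ with a functor $r\colon\CB\to\CS$ which satisfies $(*_\epsilon)$ and whose image generates $\CS$.
\end{defn}

We will often use the standard way of computing morphisms in a quotient $\CB/\CK$. Suppose that the maps in a sequence $b_0\to b_1\to\cdots$ have cones in $\CK$, and that $\colim_\ell\Hom^*(a,b_\ell)=0$ for $a$ in a set of generators of $\CK$. Then the ind-object $\colim b_\ell$ is the projection of $b_0$ to the right orthogonal of $\CK$ in $D(\CB)$, and therefore
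\begin{equation}\label{eq:telescope}
\Hom^*_{\CB/\CK}(a,b_0)=\colim_\ell\Hom^*_\CB(a,b_\ell)\quad\text{for all }a\in\CB.
\end{equation}

\begin{lemma}\label{lem:localization}
Every filling $r\colon\CB\to\CS$ is a localization.
\end{lemma}

\begin{proof}
Let $b\in\CB$. For $\epsilon N\gg0$ there exists $w\colon b\to b[2N]$ with $r(w)=v^N$. Its cone lies in $\ker r$, and $(*_\epsilon)$ gives
\begin{equation}\label{eq:invert}
\colim_\ell\Hom^*(a,b[2N\ell])\cong\Hom^*(ra,rb).
\end{equation}
By \eqref{eq:telescope} the functor $\CB/\ker r\to\CS$ is fully faithful. Its image generates.
\end{proof}

\subsection{Gluing}

\begin{prop}\label{prop:gluing}
Let $r_\pm\colon\CB_\pm\to\CS$ be fillings of sign $\pm1$. Then $\CA=\CB_+\times_\CS\CB_-$ is smooth and proper. For every localizing invariant $F$ there is a fiber sequence
\[ F(\CA)\to F(\CB_+)\oplus F(\CB_-)\to F(\CS). \]
\end{prop}

\begin{proof}
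For objects $a=(a_+,a_-,\phi\colon r_+a_+\cong r_-a_-)$ and $b$ of $\CA$ we have the triangle
\begin{equation}\label{eq:MV}
\hom(b,a)\to\hom(b_+,a_+)\oplus\hom(b_-,a_-)\to\hom(r_+b_+,r_+a_+).
\end{equation}
The last two terms have finite-dimensional cohomology in each degree, and the second map is bijective on $H^i$ for $|i|\gg0$. Hence $\CA$ is proper.

Let $p_\pm\colon\CA\to\CB_\pm$ be the projections. Choose a lift $w\colon a_-\to a_-[2N]$ of $v^N$ with $N\ll0$. The objects $a_\ell=(a_+,a_-[2N\ell],v^{N\ell}\phi)$ form a sequence with cones in $\ker p_+\cong\ker r_-$. By \eqref{eq:invert} and \eqref{eq:MV} we have
\[ \colim_\ell\Hom^*(b,a_\ell)=\Hom^*(b_+,a_+). \]
Moreover, by Lemma~\ref{lem:localization} the object $s\oplus s[1]$ lies in the essential image of $r_-$ for every $s\in\CS$, so the image of $p_+$ generates $\CB_+$. Thus $p_+$ is a localization with the same kernel as $r_-$, which gives the fiber sequence. By symmetry $p_-$ is also a localization. Denote right adjoints on Ind-completions by a superscript $R$. We have $p_+^Rp_+a=\colim a_\ell$, and applying $p_-$ yields
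\begin{equation}\label{eq:basechange}
p_-p_+^R\cong r_-^Rr_+.
\end{equation}

We turn to smoothness. For any category $\CX$ the functor
\[ D(\CA\otimes\CX)\to D(\CB_+\otimes\CX)\times_{D(\CS\otimes\CX)}D(\CB_-\otimes\CX) \]
preserves colimits and compact objects, and is fully faithful on compact generators by \eqref{eq:MV}. It is therefore fully faithful, and an object of the source is compact once its two images are. The same holds for $\CA^\op$. The image of the diagonal of $\CA$ in $D(\CB_\alpha\otimes\CB_\beta^\op)$ is the bimodule of the functor $p_\alpha p_\beta^R$. For $\alpha=\beta$ this is the diagonal of $\CB_\alpha$, which is compact. By symmetry and \eqref{eq:basechange} it remains to show that $\rho^R(\Delta_\CS)$ is compact, where
\[ \rho=r_-\otimes r_+^\op\colon D(\CB_-\otimes\CB_+^\op)\to D(\CS\otimes\CS^\op). \]

Choose generators $g_\pm$ of $\CB_\pm$ and lifts $w_\pm\colon g_\pm\to g_\pm[\pm2N]$ of $v^{\pm N}$ for some $N\gg0$. Let $C$ be the cone of the endomorphism $1-w_-\otimes w_+$ of the compact bimodule $g_-\boxtimes g_+$. On cohomology, passing from $g_-\boxtimes g_+$ to $\rho^R\rho(g_-\boxtimes g_+)$ inverts $w_-$ and $w_+$. These operators are already invertible on the kernel and cokernel of $1-w_-\otimes w_+$. Hence $\rho^R\rho C\cong C$ is compact.

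Consider the natural endomorphism $\xi=1-v^{-N}\otimes v^N$ of objects of $D(\CS\otimes\CS^\op)$. The objects $M$ for which $\rho^R\cone(\xi_M)$ is compact form a thick subcategory. We have just seen that it contains the compact generator $\rho(g_-\boxtimes g_+)$, so it contains $\Delta_\CS$. Since $\CS$ is linear over $k[v^{\pm1}]$, the endomorphism $\xi$ vanishes on $\Delta_\CS$. Hence $\Delta_\CS$ is a summand of $\cone(\xi_{\Delta_\CS})$, and $\rho^R(\Delta_\CS)$ is compact.
\end{proof}

\subsection{The graded projective line}\label{subsec:P1}
Let $\CC$ be smooth and proper. For a graded variable $z$ we write $\CC[z]=\CC\otimes\Perf(k[z])$, and similarly $\CC[z^{\pm1}]$. Since $k[z]$ is a free associative algebra, a functor out of $\CC[z]$ is given by a functor $R$ out of $\CC$ and a natural transformation $R\to R[\deg z]$. If the transformation is zero, the functor factors through the augmentation $\CC[z]\to\CC$.

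Given a localizing invariant $F$, let $\Nil_\epsilon$ be the fiber of the map $F(\CC[v^\epsilon])\to F(\CC)$ induced by the augmentation, so that $F(\CC[v^\epsilon])=F(\CC)\oplus\Nil_\epsilon$. Define
\[ \overline{F}(\CC[v^{\pm1}])=\cone\big(\Nil_+\oplus\Nil_-\to F(\CC[v^{\pm1}])\big). \]

\begin{lemma}\label{lem:P1}
We have $\overline{F}(\CC[v^{\pm1}])\cong F(\CC)\oplus F(\CC)[1]$, where the inclusion of the first summand is induced by $\CC\to\CC[v^{\pm1}]$.
\end{lemma}

\begin{proof}
The categories $\CC[v]$ and $\CC[v^{-1}]$ are fillings of $\CC[v^{\pm1}]$. Consider the functors $O(c)=(c,c,\id)$ and $O'(c)=(c,c[-2],v^{-1})$ from $\CC$ to their fiber product. By \eqref{eq:MV} both are fully faithful, and $\hom(O'c,Oc')=0$. The cones of $(\id,v^{-1})\colon Oc\to O'c$ generate $\ker p_+$, and the objects $p_+Oc$ generate $\CC[v]$. Hence $O$ and $O'$ define a semiorthogonal decomposition. By Proposition~\ref{prop:gluing} the spectrum in question is the cone of the endomorphism $\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$ of $F(\CC)^{\oplus2}$.
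\end{proof}

\section{Twice punctured surfaces}\label{sec:surfaces}

\subsection{Statement}
Let $\CC$ be a smooth proper category and set
\[ \CS=\CC[v^{\pm1}]\times\CC[v^{\pm1}],\qquad\overline{F}(\CS)=\overline{F}(\CC[v^{\pm1}])^{\oplus2}. \]
Fix a sign $\epsilon$ and an integer $g\geq1$, and put $d=2\epsilon$ and $n=4g$. Assume that we are given auto-equivalences $A_h,B_h$ of $\CC$ for $0\leq h<g$ and an isomorphism
\begin{equation}\label{eq:relation}
(A_0B_0A_0^{-1}B_0^{-1})\cdots(A_{g-1}B_{g-1}A_{g-1}^{-1}B_{g-1}^{-1})\cong[2d-n].
\end{equation}
Let $\Gamma$ be the group generated by the $A_h$ and $B_h$.

\begin{prop}\label{prop:filling}
These data determine a filling $r=(r_1,r_2)\colon\CB\to\CS$ of sign $\epsilon$ and functors $\iota_1,\iota_2\colon\CC[v^\epsilon]\to\CB$ with the following properties.
\begin{enumerate}
\item[(a)] The functors $r_1\iota_1$ and $r_2\iota_2$ are the natural functor $\CC[v^\epsilon]\to\CC[v^{\pm1}]$, while $r_1\iota_2$ and $r_2\iota_1$ factor through the augmentation.
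\item[(b)] For a localizing invariant $F$ let $\overline{F}(\CB)$ be the cone of $(\iota_1,\iota_2)\colon\Nil_\epsilon^{\oplus2}\to F(\CB)$. If $F(\CC)=0$, then $\overline{F}(\CB)=0$.
\item[(c)] If $K(\CC)$ is connective, then so is $\overline{K}(\CB)$, and the image of
\[ \pi_0\overline{K}(\CB)\to\pi_0\overline{K}(\CS)=K_0(\CC)^{\oplus2} \]
consists of the pairs whose two entries agree in the coinvariants $K_0(\CC)_\Gamma$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section.

\subsection{Cycles of triangles}
The following lemma will be applied once for each puncture.

\begin{lemma}\label{lem:cycle}
Let $\CP$ be a category generated by the images of functors $R_j\colon\CC\to\CP$, $j\in\BZ/n$. Let $f$ be a transitive permutation of $\BZ/n$, and suppose that there are triangles of functors
\[ R_{f(j)}\psi_j\to R_j\to Y_j, \]
where the $\psi_j$ are auto-equivalences of $\CC$ with $\psi_{f^{n-1}(0)}\cdots\psi_{f(0)}\psi_0\cong[-2\eta]$ for a sign $\eta$. Let $z\colon R_0[-2\eta]\to R_0$ be the composition of the first maps around the cycle. Assume the following for all $c,c'\in\CC$.
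\begin{enumerate}
\item[(i)] We have $\hom(R_ic,Y_jc')=0$ for $i\neq j$, and $R_j\to Y_j$ induces an isomorphism $\hom(c,c')\cong\hom(R_jc,Y_jc')$.
\item[(ii)] The spaces $\Hom^*(Y_jc,a)$ are finite-dimensional for all $a\in\CP$.
\item[(iii)] We have $\Hom^i(R_0c,R_0c')=0$ for $\eta i\ll0$.
\end{enumerate}
Then $(R_0,z)\colon\CC[z]\to\CP$ and the functors $Y_j$ with $j\neq0$ are fully faithful and define a semiorthogonal decomposition of $\CP$. The quotient of $\CP$ by the images of all the $Y_j$ is $\CC[z^{\pm1}]$, and the quotient functor satisfies $(*_\eta)$.
\end{lemma}

\begin{proof}
The cone of $z$ is an iterated extension of $Y_0$ and of twists of the $Y_j$ with $j\neq0$. By (i) the map
\[ \hom(c,c')\otimes k[z]\to\hom(R_0c,R_0c') \]
becomes an isomorphism after taking the cone of $z$ on both sides. Its cone therefore has periodic cohomology, which vanishes by (iii). So $(R_0,z)$ is fully faithful.

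The triangles and (i) show that $Y_j$ is fully faithful, and that $\hom(Y_ic,Y_jc')=0$ unless $j\in\{i,f(i)\}$. Hence in the list $Y_{f(0)},\dots,Y_{f^{n-1}(0)},R_0$ there are no morphisms from later to earlier terms. The list generates $\CP$, which gives the decomposition. The quotient by the $Y_j$ with $j\neq0$ is thus $\CC[z]$, and in it $Y_0$ is the cone of $z$. This identifies the quotient by all the $Y_j$. Finally, $(*_\eta)$ holds on the generators $R_0c$ and $Y_jc$ by the first step, (i) and (ii).
\end{proof}

\subsection{The construction}
Define an involution $i\mapsto\ib$ of $\BZ/n$ by $4h\leftrightarrow4h+2$ and $4h+1\leftrightarrow4h+3$. Set
\[ \theta_{4h+2}=A_h[1],\qquad\theta_{4h+1}=B_h[1],\qquad\theta_\ib=\theta_i^{-1}. \]
Let $d_{n-1}=d$, and $d_i=0$ for all other $i$. We put
\[ f(j)=\overline{j-1},\qquad\psi_j=\theta_{j-1}[1-d_{j-1}]. \]
The permutation $f$ is transitive, since it acts by
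\[ 4h+4\mapsto4h+1\mapsto4h+2\mapsto4h+3\mapsto4h. \]
Up to even shifts, the functors $\psi_j$ met along these four steps are $B_h^{-1},A_h^{-1},B_h,A_h$. The shifts contained in the $\theta_i$ cancel around the cycle, so \eqref{eq:relation} gives
\begin{equation}\label{eq:monodromy}
\psi_{f^{n-1}(0)}\cdots\psi_{f(0)}\psi_0\cong[2d-n][n-d]=[d].
\end{equation}

Let $H$ be the graded path algebra of the cyclic quiver with vertices $\BZ/n$ and arrows $i\to i+1$ of degree $d_i$. The category $\CH=\CC\otimes\Perf(H)$ is smooth. The vertices give functors $P_i\colon\CC\to\CH$ and the arrows give maps $x_i\colon P_i\to P_{i+1}[d_i]$. The space $\Hom^*(P_ic,P_jc')$ is the tensor product of $\Hom^*(c,c')$ with the span of the paths from $i$ to $j$. Let $s_i\colon S_i\to P_i$ be the fiber of $x_i$. The natural maps induce isomorphisms
\begin{equation}\label{eq:simples}
\begin{aligned}
\hom(S_ic,P_jc')&\cong\delta_{ij}\hom(c,c'),\\
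\hom(P_{j+1}c,S_ic'[1-d_i])&\cong\delta_{ij}\hom(c,c').
\end{aligned}
\end{equation}
Let $t\colon P_0\to P_0[d]$ be the full cycle. By Lemma~\ref{lem:cycle}, the category $\CH$ has a semiorthogonal decomposition into $\CC[t]$ and $n-1$ copies of $\CC$. Its quotient by the $S_i$ is $\CC[t^{\pm1}]$, and the quotient functor satisfies $(*_\epsilon)$.

Let $\CV$ be the product of $2g$ copies of $\CC$, one for each pair $\{i,\ib\}$. Choose an element $i$ in each pair, let $e_i\colon\CC\to\CV$ be the inclusion of the corresponding factor, and set $e_\ib=e_i\theta_\ib$. Define $\sigma\colon\CV\to\CH$ by
\[ \sigma e_i=S_i\oplus S_\ib\theta_i. \]
This formula then holds for all $i\in\BZ/n$. Let $\CT$ be the category of triples
\[ (V,M,\phi),\qquad V\in\CV,\quad M\in\CH,\quad\phi\colon\sigma V\to M. \]
The morphism complex from $(V,M,\phi)$ to $(V',M',\phi')$ is
\begin{equation}\label{eq:homT}
\fib\big(\hom(V,V')\oplus\hom(M,M')\to\hom(\sigma V,M')\big).
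\end{equation}
The category $\CT$ has a semiorthogonal decomposition into $\CV$ and $\CH$. The gluing bimodule is given by a functor out of the smooth category $\CV$ and hence is compact. Therefore $\CT$ is smooth \cite[Thm.~3.24]{LS}.

Consider the following functors $\CC\to\CT$, where $\mathrm{pr}\colon\sigma e_i\to S_i$ is the projection:
\begin{align*}
R_i&=(0,P_i,0),&Q_i&=(e_i,\,P_i\oplus P_\ib\theta_i,\,s_i\oplus s_\ib),\\
R_i^+&=(e_i,P_i,s_i\circ\mathrm{pr}),&Z_i&=(e_i,S_i,\mathrm{pr}).
\end{align*}
We have $Q_i\cong Q_\ib\theta_i$, and there are triangles
\begin{equation}\label{eq:triangles}
R_\ib\theta_i\to Q_i\to R_i^+,\qquad Z_i\to R_i^+\to R_{i+1}[d_i].
\end{equation}
Let $\CQ,\CZ\subset\CT$ be generated by the images of the $Q_i$ and of the $Z_i$ respectively. We define
\[ \CB=\CT/\CZ,\qquad\CP=\CT/\CQ. \]
As a quotient of a smooth category, $\CB$ is smooth.

Let $q_j\colon Q_{j-1}[-d_{j-1}]\to R_j$ be the composition of the two right-hand maps in \eqref{eq:triangles}. Its restriction along the inclusion $R_{j-1}\to Q_{j-1}$ is $x_{j-1}$. Put $W_j=\cone(q_j)$ and $Y_j=Z_{j-1}[1-d_{j-1}]$. The octahedral axiom gives a triangle
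\begin{equation}\label{eq:W}
R_{f(j)}\psi_j\to W_j\to Y_j.
\end{equation}

\begin{lemma}\label{lem:orthogonal}
\begin{enumerate}
\item[(a)] There are no morphisms between $\CQ$ and $\CZ$ in either direction.
\item[(b)] The map $q_j$ is surjective on $\Hom^*(Q_ic,-)$ for all $i$ and $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:homT}, for any $T=(V,M,\phi)$ we have
\begin{align*}
\hom(Z_ic,T)&=\fib\big(\hom(e_ic,V)\to\hom(S_\ib\theta_ic,M)\big),\\
\hom(Q_ic,T)&=\fib\big(\hom(e_ic,V)\to\hom(P_{i+1}c[d_i]\oplus P_{\ib+1}\theta_ic[d_\ib],M[1])\big).
\end{align*}
Take $T=Q_jc'$ in the first line and $T=Z_jc'$ in the second. If $j\notin\{i,\ib\}$, all terms vanish by \eqref{eq:simples}. Otherwise we can assume $j=i$, because $Q_i\cong Q_\ib\theta_i$. Then both arrows are the isomorphisms \eqref{eq:simples}. This proves (a).

For $T=R_lc'$ the second line shows that the projection $\CT\to\CH$ acts on $\Hom^*(Q_ic,T)$ by precomposition with $x_i\oplus x_\ib$. This is injective. The map $R_{\bar l}\theta_l\to Q_l$ becomes split injective in $\CH$, so it is injective on $\Hom^*(Q_ic,-)$. Hence $Q_l\to R_l^+$ is surjective on $\Hom^*(Q_ic,-)$. By (a) the map $R_l^+\to R_{l+1}[d_l]$ is bijective on it, and (b) follows.
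\end{proof}

\subsection{The second puncture}
In $\CP$ the map $R_j\to W_j$ is invertible, so \eqref{eq:W} gives triangles $R_{f(j)}\psi_j\to R_j\to Y_j$.

\begin{lemma}\label{lem:P}
With these triangles, $\CP$ satisfies the hypotheses of Lemma~\ref{lem:cycle} for $\eta=-\epsilon$.
\end{lemma}

\begin{proof}
The $R_i$ and $R_i^+$ generate $\CT$, so by \eqref{eq:triangles} the $R_i$ generate $\CP$. The condition on the $\psi_j$ is \eqref{eq:monodromy}. By Lemma~\ref{lem:orthogonal}(a), morphisms in $\CP$ to or from objects of $\CZ$ can be computed in $\CT$. Hence (i) and (ii) follow from \eqref{eq:simples} and \eqref{eq:homT}.

For (iii), put $j_\ell=f^\ell(0)$, $c_0=c'$ and $c_{\ell+1}=\psi_{j_\ell}c_\ell$. We construct a sequence $T_0\to T_1\to\cdots$ in $\CT$ together with triangles
\[ R_{j_\ell}c_\ell\to T_\ell\to U_\ell, \]
where $U_\ell$ is an iterated extension of the objects $Y_{j_a}c_a$ with $a<\ell$. Start with $T_0=R_0c'$, and let $T_{\ell+1}$ be the cone of the composition of $q_{j_\ell}$ with $R_{j_\ell}c_\ell\to T_\ell$. Then $T_{\ell+1}$ is an extension of $U_\ell$ by $W_{j_\ell}c_\ell$, and \eqref{eq:W} provides the next triangle.

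The maps $T_\ell\to T_{\ell+1}$ have cones in $\CQ$, and by Lemma~\ref{lem:orthogonal} they are zero on $\Hom^*(Q_ic,-)$ for all $i$ and $c$. Thus \eqref{eq:telescope} gives
\[ \Hom^i_\CP(R_0c,R_0c')=\colim_\ell\Hom^i_\CT(R_0c,T_\ell). \]
If $j_\ell=0$, then $c_\ell\cong c'[d\ell/n]$. Hence for $\epsilon i\gg0$ we have $\Hom^i(R_0c,Y_{j_\ell}c_\ell)=0$ for all $\ell\geq0$ simultaneously. For such $i$, every element of $\Hom^i(R_0c,T_\ell)$ lifts to $R_{j_\ell}c_\ell$. The lift has no component along the constant path, so it factors through $x_{j_\ell-1}$ and hence through $q_{j_\ell}$. The element therefore vanishes in $T_{\ell+1}$, and the colimit is zero.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:filling}}
The composition $\CT\to\CH\to\CC[t^{\pm1}]$ vanishes on $\CZ$ and defines $r_1$. By Lemma~\ref{lem:P} we have the functor
\[ r_2\colon\CB\to\CT/\langle\CQ,\CZ\rangle\cong\CC[z^{\pm1}]. \]
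We identify both targets with $\CC[v^{\pm1}]$ by setting $t=v^\epsilon=z^{-1}$. Since $r(R_0c)=(c,c)$, the image of $r$ generates $\CS$.

We check $(*_\epsilon)$. For $a,b\in\CT$ the cone of $\hom_\CT(a,b)\to\hom_\CB(a,b)$ is the shift of $\hom(-,b)\otimes_\CZ\hom(a,-)$. By Lemma~\ref{lem:orthogonal}(a), $\CZ$ embeds into $\CP$ and this expression does not change if we replace $\CT$ by $\CP$. We obtain a triangle
\begin{equation}\label{eq:square}
\hom_\CT(a,b)\to\hom_\CB(a,b)\oplus\hom_\CP(a,b)\to\hom(r_2a,r_2b).
\end{equation}
By \eqref{eq:homT} the projection $\CT\to\CH$ changes morphism complexes only by complexes with finite-dimensional total cohomology. So $\CT\to\CC[t^{\pm1}]$ satisfies $(*_\epsilon)$, while $\CP\to\CC[z^{\pm1}]$ satisfies $(*_{-\epsilon})$. It follows from \eqref{eq:square} that $\Hom^i_\CB(a,b)$ is finite-dimensional and vanishes for $\epsilon i\ll0$. For $\epsilon i\gg0$ we have $\Hom^i_\CP(a,b)=0$, and the composition
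\[ \Hom^i_\CT(a,b)\to\Hom^i_\CB(a,b)\to\Hom^i(r_1a,r_1b) \]
is bijective. In this range $r_1$ splits the long exact sequence of \eqref{eq:square}, and $(r_1,r_2)$ is bijective on $\Hom^i$. Hence $r$ is a filling.

(a) Let $\iota_1=(R_0,t)$. In $\CB$ the first map of \eqref{eq:W} is invertible, which gives maps
\[ y_j\colon R_j\to W_j\cong R_{f(j)}\psi_j. \]
Let $u\colon R_0\to R_0[d]$ be their composition around the cycle, and let $\iota_2=(R_0,u)$. By construction $r_1(t)=v^\epsilon$ and $r_2(u)=z^{-1}=v^\epsilon$. Each $x_i$ factors through $Q_i$, so $r_2(t)=0$. Each $r_1(x_i)$ is invertible, so $r_1(q_j)$ is split surjective. Hence $r_1(y_j)=0$ and $r_1(u)=0$.

(b) The functor $\iota_1$ factors through $\CT$, which has a semiorthogonal decomposition into $\CC[t]$ and $n-1+2g$ copies of $\CC$. The Verdier sequences $\CZ\to\CT\to\CB$ and $\CZ\to\CP\to\CC[v^{\pm1}]$ identify the cone of $F(\CT)\to F(\CB)$ with the cone of $F(\CP)\to F(\CC[v^{\pm1}])$. Using (a) we get a fiber sequence
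\[ F(\CC)^{\oplus(n+2g)}\to\overline{F}(\CB)\to C,\qquad C=\cone\big(F(\CP)\oplus\Nil_\epsilon\to F(\CC[v^{\pm1}])\big). \]
By Lemma~\ref{lem:P} we have $F(\CP)=F(\CC[v^{-\epsilon}])\oplus F(\CC)^{\oplus(n-1)}$. By Lemma~\ref{lem:P1}, $C$ is therefore the cone of a map $F(\CC)^{\oplus(n-1)}\to F(\CC)[1]$. This proves (b).

(c) Take $F=K$. Then $\pi_iC=0$ for $i\leq0$, so $\overline{K}(\CB)$ is connective and $K_0(\CT)$ surjects onto $\pi_0\overline{K}(\CB)$. The group $K_0(\CT)$ is generated by the classes of the $R_jc$ and $R_j^+c$, and in $\CB$ we have $R_j^+\cong R_{j+1}[d_j]$. Hence the $R_jc$ generate $\pi_0\overline{K}(\CB)$.

Let $\gamma_\ell=\psi_{f^{\ell-1}(0)}\cdots\psi_0$ for $0\leq\ell\leq n$. Since the $r_1(x_i)$ and $r_2(y_j)$ are invertible, the class of $R_{f^\ell(0)}\gamma_\ell c$ maps to $([\gamma_\ell c],[c])$. We have $\gamma_0=\id$, and the $\gamma_\ell$ generate the image of $\Gamma$ in $\Aut K_0(\CC)$. This gives the stated image. \qed

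\part{Equivariant categories of geometric categories}

\section{Closed surfaces}\label{sec:closed}

\subsection{The shift as a product of commutators}
For $\epsilon=-1$ the shift in \eqref{eq:relation} is never zero. The next lemma provides coefficients for which the relation can still be solved.

\begin{lemma}\label{lem:commutator}
There exists a smooth proper category $\CC_0\neq0$ over $\BC$ with a full exceptional collection, and an integer $s>0$, such that the shift $[-s]$ is isomorphic to a product of commutators of auto-equivalences of $\CC_0$.
\end{lemma}

\begin{proof}
Let $E$ be the elliptic curve with an automorphism of order $3$ fixing the origin. Let $\mu_3$ act diagonally on $E\times E$, and set $\CC_0=\Perf([E\times E/\mu_3])$. The surface $E\times E$ has no non-zero invariant $1$-forms or bicanonical forms, so the minimal resolution of the quotient is rational by Castelnuovo's criterion. The group acts freely outside finitely many points. By Ishii and Ueda \cite{IU}, $\CC_0$ therefore has a semiorthogonal decomposition into the derived category of the minimal resolution and an exceptional collection. So it has a full exceptional collection.

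Let $\Aut\CC_0$ be the group of isomorphism classes of auto-equivalences. We have to show that $[1]$ is torsion in its abelianization, that is, that every homomorphism $\lambda\colon\Aut\CC_0\to\BQ$ vanishes on $[1]$.

On $E$ consider the spherical twist $T$ by $\CO_E$ and the functor $L=-\otimes\CO_E(0)$. They satisfy $TLT\cong LTL$ and $(TL)^6\cong[2]$, see \cite[Sec.~3d]{ST}. Their kernels have natural $\mu_3$-linearizations. The linearization of an invertible kernel is unique up to a character, so the two relations hold for the linearized kernels up to central elements of order dividing $3$. Letting these kernels act on the first factor of $E\times E$ gives elements $T_1,L_1\in\Aut\CC_0$, compatibly with composition \cite{Ploog}. We find
\[ \lambda(T_1)=\lambda(L_1),\qquad\lambda([2])=12\lambda(L_1). \]

For coprime integers $a,b$ let $L_{a,b}\in\Aut\CC_0$ be the twist by the invariant divisor $\{(p,q):ap+bq=0\}$, so that $L_{1,0}=L_1$. These elements are all conjugate under $\mathrm{GL}_2(\BZ)$, which acts on $E\times E$ and commutes with $\mu_3$. The divisor of the function $\wp(p)-\wp(q)$ shows that $L_{1,1}L_{1,-1}\cong L_{1,0}^2L_{0,1}^2$ up to a character of $\mu_3$. Hence $2\lambda(L_1)=4\lambda(L_1)$, and $\lambda([1])=0$.
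\end{proof}

\subsection{A criterion for geometricity}\label{subsec:geometric}
We use the following consequence of results of Efimov and Orlov.

\begin{thm}[\cite{Efimov,Orlov}]\label{thm:Efimov}
Let $\CA$ be a smooth proper category over a field. Assume that the class of its diagonal lies in the image of
\[ K_0(\CA)\otimes K_0(\CA^\op)\to K_0(\CA\otimes\CA^\op). \]
Then $\CA$ is admissible in $\Perf(X)$ for a smooth projective variety $X$.
\end{thm}

Indeed, a smooth proper category is homotopically finitely presented \cite{TV}. For such categories the main theorem of \cite{Efimov} says that the assumption holds if and only if $\CA$ is the quotient of a proper category $\CE$ with a full exceptional collection by a subcategory generated by one object. Since $\CE$ and $\CA$ are smooth and proper, the quotient functor has an adjoint, which embeds $\CA$ as an admissible subcategory of $\CE$. By \cite[Thm.~5.8]{Orlov}, $\CE$ is admissible in $\Perf(X)$ for a smooth projective variety $X$.

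\subsection{Proof of Theorem~\ref{thm:construction}}
Fix an expression of $[-s]$ as a product of $g_0$ commutators of pairs $(\alpha_h,\beta_h)$ of auto-equivalences of $\CC_0$. Choose a multiple $N$ of $4$ such that $g=Ns/4-1$ is at least $g_0+m$, and set
\[ \CC=\CC_0^{\otimes N}\otimes_\BC\CD. \]
This category has a semiorthogonal decomposition into copies of $\CD$, and
\[ K_0(\CC)=K_0(\CC_0)^{\otimes N}\otimes K_0(\CD). \]

Let $\CB_+$ be the filling of Proposition~\ref{prop:filling} for $\epsilon=1$ and the single pair $(\id,\id)$. In this case $2d-n=0$. Let $\CB_-$ be the filling for $\epsilon=-1$ and the following $g$ pairs:
\begin{itemize}
\item the $g_0$ pairs $(\alpha_h^{\otimes N}\otimes\id,\ \beta_h^{\otimes N}\otimes\id)$,
\item the $m$ pairs $(\id\otimes\Phi_i,\ \id)$,
\item $g-g_0-m$ copies of $(\id,\id)$.
\end{itemize}
The product of their commutators is $[-Ns]=[-4-4g]$, as required by \eqref{eq:relation}. We define
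\[ \CA=\CA(\CD,\Phi)=\CB_+\times_\CS\CB_-. \]
By Proposition~\ref{prop:gluing} it is smooth and proper. By Proposition~\ref{prop:filling}(a) the composition
\[ \Nil_+^{\oplus2}\oplus\Nil_-^{\oplus2}\to F(\CB_+)\oplus F(\CB_-)\to F(\CS) \]
is, up to signs, the map whose cone is $\overline{F}(\CS)$. Hence for every localizing invariant there is a fiber sequence
\begin{equation}\label{eq:final}
F(\CA)\to\overline{F}(\CB_+)\oplus\overline{F}(\CB_-)\to\overline{F}(\CS).
\end{equation}

(a) Take $F=K$. By Proposition~\ref{prop:filling}(c) and Lemma~\ref{lem:P1} the last two terms of \eqref{eq:final} are connective. So $K_i(\CA)=0$ for $i<-1$, and $K_{-1}(\CA)$ is the cokernel of the second map on $\pi_0$. By Proposition~\ref{prop:filling}(c) this is the group of coinvariants of $K_0(\CC)$ under all functors in our list. Thus
\[ K_{-1}(\CA)\cong\Lambda\otimes K_0(\CD)_\Phi, \]
where $\Lambda$ is the group of coinvariants of $K_0(\CC_0)^{\otimes N}$ under the $\alpha_h^{\otimes N}$ and $\beta_h^{\otimes N}$. The Euler pairing of $\CC_0$ is invariant under auto-equivalences, and takes the value $1$ on an exceptional object. Since $N$ is even, it induces a surjection $\Lambda\to\BZ$.

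(b) By the proof of (a) the spectra $K(\CA)$ and $K(\CA^\op)\simeq K(\CA)$ are connective. Consider the localizing invariant
\[ F(\CX)=\cone\big(K(\CX)\otimes_{K(k)}K(\CA^\op)\to K(\CX\otimes\CA^\op)\big). \]
It vanishes on $\Perf(k)$, and hence on $\CC$, which has a full exceptional collection. By Proposition~\ref{prop:filling}(b), Lemma~\ref{lem:P1} and \eqref{eq:final} it vanishes on $\CA$. Taking $\pi_0$ and using connectivity we obtain
\[ K_0(\CA)\otimes K_0(\CA^\op)\cong K_0(\CA\otimes\CA^\op). \]
So Theorem~\ref{thm:Efimov} applies.

(c) All categories, functors and natural transformations in Section~\ref{sec:surfaces} are functorial in $(\CD,\Phi)$. In particular, an action of $G$ on this pair induces an action on the diagram $\CB_+\to\CS\leftarrow\CB_-$ and on $\CA$.

Taking invariants is a limit, so it commutes with fiber products and with forming the category of triples $\CT$. In characteristic zero invariants agree with coinvariants \cite[Sec.~3]{BP}, so they also commute with quotients, and with tensor products by a category with trivial action. Finally, every equivariant object is a summand of an induced one. Hence $\CZ^G$ and $\CQ^G$ are generated by the images of $\CC^G$ under the $Z_i$ and the $Q_i$. This shows $\CA^G\cong\CA(\CD^G,\Phi^G)$.

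A field extension $k\subset k'$ clearly commutes with the construction of the fillings. The natural functor from $\CA\otimes_kk'$ to the fiber product of the extended fillings is fully faithful by \eqref{eq:MV}. Its image contains $\ker p_+$ and generates the quotient $\CB_+\otimes_kk'$, so it is an equivalence. \qed

\section{Proof of results}\label{sec:proofs}

\subsection{Quivers of type $A$}\label{subsec:typeA}
Let $p$ be an odd prime, and let $\CD$ be the derived category of the linearly oriented quiver $A_{p-1}$ over $\BC$. The Auslander--Reiten translation $\tau$ moves each non-projective simple module to the next simple module, and sends the class of the projective one to minus the sum of all simple classes. Hence $K_0(\CD)\cong\BZ[\zeta]$ for a primitive $p$-th root of unity $\zeta$, and $\tau$ acts by $\zeta$. For $\Phi=\tau[1]$ we get
\[ K_0(\CD)_\Phi=\BZ[\zeta]/(1+\zeta)=0. \]

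Let $G=\BZ/p$ act trivially on $\CD$, and twist the trivial equivariant structure of $\Phi$ by a non-trivial character $\chi$. Then $\CD^G=\CD\otimes\Perf(BG)$ has a full exceptional collection, and $\Phi^G$ is the product of $\Phi$ with the twist by $\chi$. Therefore
\begin{equation}\label{eq:odd}
K_0(\CD^G)_{\Phi^G}=\BZ[\zeta][\chi]/(\chi^p-1,\,1+\zeta\chi)=\BZ[\zeta]/(2)\neq0.
\end{equation}

\subsection{Weighted projective lines}\label{subsec:tubular}
Let $E$ be an elliptic curve over a field $k_0\supset\BC$ whose $2$-torsion points $p_1=0,p_2,p_3,p_4$ are rational. Let
\[ \CD=\Perf([E/\{\pm1\}]). \]
The stack is a weighted projective line of type $(2,2,2,2)$. By \cite{GL} it has a full exceptional collection of line bundles, and its Picard group is generated by the $\CO(p_i)$.

Let $\Phi_1,\dots,\Phi_4$ be the twists by the $\CO(p_i)$, and let
\[ \Phi_5(M)=\cone\big(R\Gamma(E,M)\otimes\CO_E\to M\big). \]
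These are auto-equivalences of $\Perf(E)$ whose kernels have natural $\{\pm1\}$-linearizations, so they define auto-equivalences of $\CD$.

In $K_0(\CD)_\Phi$ all line bundles have the same class, so this group is generated by $[\CO]$. The skyscraper sheaf $\CO_{p_1}$ with its trivial linearization satisfies $[\Phi_5\CO_{p_1}]=[\CO_{p_1}]-[\CO]$. Hence
\begin{equation}\label{eq:vanish}
K_0(\CD)_\Phi=0.
\end{equation}

Let $G=\BZ/2$ act on $\CD$ by twisting with the sign character. The $\Phi_i$ are linear over the representations of $\{\pm1\}$, and hence $G$-equivariant. By Elagin's duality \cite{Elagin}, see also \cite[Sec.~2]{PPZ}, we have $\CD^G\cong\Perf(E)$, and the $\Phi_i^G$ are the auto-equivalences of $\Perf(E)$ we started with.

Consider the surjection
\[ \Sigma\colon K_0(E)\xrightarrow{\det}\operatorname{Pic}(E)\to E(k_0), \]
where the second map sends a divisor to its sum. For $i\leq4$ the functor $\Phi_i$ changes $\Sigma(M)$ by a multiple of $p_i$. The functor $\Phi_5$ changes $[M]$ by a multiple of $[\CO_E]$, and so preserves $\Sigma$. We obtain a surjection
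\begin{equation}\label{eq:even}
K_0(\CD^G)_{\Phi^G}\twoheadrightarrow E(k_0)/E[2].
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}
Choose a subgroup $C\subset G$ of prime order $p$, with $p=2$ if $G$ has even order. Let $(\CD,\Phi)$ be the pair with $C$-action from Section~\ref{subsec:typeA} if $p$ is odd, and from Section~\ref{subsec:tubular} with $k_0=\BC$ if $p=2$. Let $(\CD',\Phi')$ be the coinduced pair with $G$-action. Thus $\CD'$ is a product of $[G:C]$ copies of $\CD$, the $\Phi_i'$ act factorwise, and taking $G$-invariants gives back $(\CD^C,\Phi^C)$.

The category $\CD'$ has a full exceptional collection and $K_0(\CD')_{\Phi'}=0$. By Theorem~\ref{thm:construction}(b), $\CA=\CA(\CD',\Phi')$ is admissible in the derived category of a smooth projective variety. The category $\CD^C$ has no negative $K$-groups. So by parts (a) and (c) the group $G$ acts on $\CA$ and
\[ K_{-1}(\CA^G)\cong\Lambda\otimes K_0(\CD^C)_{\Phi^C}\twoheadrightarrow K_0(\CD^C)_{\Phi^C}. \]
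For odd $p$ the target is non-zero by \eqref{eq:odd}. For $p=2$ it surjects onto $E(\BC)/E[2]\cong E(\BC)$ by \eqref{eq:even}. \qed

\subsection{Proof of Theorem~\ref{thm:forms}}
Let $E_0$ be the complex elliptic curve $Y^2=X^3-X$, and let $E$ be its quadratic twist
\[ (x^3-x)Y^2=X^3-X \]
over $k_0=\BC(x)$. The $k_0$-points of $E$ are the morphisms $E_0\to E_0$ which commute with $-1$. Hence $E(k_0)=E[2]\oplus\End(E_0)$, and
\begin{equation}\label{eq:MW}
E(k_0)/(2E(k_0)+E[2])\neq0.
\end{equation}

Let $(\CD,\Phi)$ and $G=\BZ/2$ be as in Section~\ref{subsec:tubular}. We have $k=k_0(y)$. Let $G$ act on $k'=k(\sqrt y)$ as the Galois group, and consider the twisted form
\[ \CD'=(\CD\otimes_{k_0}k')^G \]
with its induced auto-equivalences $\Phi'$. By Galois descent, $(\CD',\Phi')$ and $(\CD,\Phi)$ become equivalent over $k'$. In particular, $\CD'$ is smooth and proper over $k$. Let $\CA=\CA(\CD',\Phi')$. By \eqref{eq:vanish} and Theorem~\ref{thm:construction}(b),(c) the category $\CA\otimes_kk'$ is geometric.

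It remains to show that $K_{-1}(\CA)\neq0$. Let $\nu$ be the involution $-1$ of $E$. The category $\CD$ consists of the perfect modules over the skew group algebra $\CO_E\oplus\CO_E\nu$ on $E/\{\pm1\}=\BP^1$, and $G$ acts by $\nu\mapsto-\nu$. Hence $\CD'$ consists of the perfect modules over
\[ \CR=\CO_{E_k}\oplus\CO_{E_k}s,\qquad s=\nu\sqrt y,\quad s^2=y. \]
This algebra has finite homological dimension, since it becomes the skew group algebra over $k'$. So $\CD'$ is the bounded derived category of coherent $\CR$-modules, and has no negative $K$-groups. The functor
\[ I\colon\Perf(E)=\CD^G\to(\CD\otimes_{k_0}k')^G=\CD' \]
intertwines $\Phi^G$ and $\Phi'$, and is given by extension of scalars from $\CO_E$ to $\CR$.

The algebra $\CR$ is obtained from the skew polynomial algebra $\CO_E[s;\nu]$ by inverting the non-zero elements of $k_0[s^2]$. Extension of scalars identifies $K_0(E)$ with the Grothendieck group of coherent $\CO_E[s;\nu]$-modules. This follows from Quillen's theorem on filtered rings \cite[\S6, Thm.~7]{Quillen} and the Mayer--Vietoris sequence for an affine cover of $\BP^1$. By the localization sequence, $I\colon K_0(E)\to K_0(\CD')$ is surjective, and its kernel is generated by the classes of modules $M$ killed by a non-zero polynomial in $s^2$. Such a module is coherent over $\CO_E$, and has the standard two-term resolution by the modules induced from $\nu^*M$ and $M$. Its class is therefore $[M]-[\nu^*M]$, which $\Sigma$ sends to $2\Sigma(M)$.

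Hence $\Sigma$ descends to a surjection $K_0(\CD')\to E(k_0)/2E(k_0)$. As in \eqref{eq:even}, it induces a surjection from $K_0(\CD')_{\Phi'}$ onto the non-zero group \eqref{eq:MW}. By Theorem~\ref{thm:construction}(a) we conclude that $K_{-1}(\CA)\neq0$, so $\CA$ is not geometric. \qed

\end{document}
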